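\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{mc}[theorem]{Main Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{discussion}[theorem]{Discussion}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\PA}{\mathrm{PA}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\scl}{\operatorname{sc}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\covM}{\operatorname{cov}(\mathcal M)}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\cK}{\mathscr K}
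\newcommand{\cT}{\mathscr T}
\newcommand{\cF}{\mathscr F}
\newcommand{\cU}{\mathscr U}
\newcommand{\stage}[1]{\medskip\noindent\underline{Stage #1}:}

\begin{document}

\title{Models of PA which are determined by their order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in ZFC that every model of PA has a non-standard elementary extension $N$ with two properties. First, for non-standard $a,b\in N$, the linear orders $[0,a)$ and $[0,b)$ are isomorphic only if $\log a/\log b$ is infinitely close to $1$. Shelah obtained this for countable models from $\diamondsuit_{\aleph_1}$ and conjectured it in general. Second, every model of PA with the order type of $N$ is isomorphic to $N$. Hence distinct completions of PA have distinct classes of order types of non-standard models, which answers a question of Friedman. We also show that the cardinality $\aleph_1$ in Shelah's theorem cannot be obtained in ZFC, and we find which initial segments are necessarily isomorphic in $\aleph_1$-saturated models.
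\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $a,b$ be non-standard members of a model $M$ of Peano Arithmetic. If $M$ is countable, the linear orders $[0,a)$ and $[0,b)$ are isomorphic. For arbitrary $M$, two equivalence relations from Shelah's paper \cite{Sh924} are relevant:
\begin{itemize}
\item $aE^3b$ iff $\log a/\log b$ is infinitely close to $1$;
\item $aE^4b$ iff $a<b^n$ and $b<a^n$ for some standard $n$.
\end{itemize}
Shelah proved that $aE^3b$ always implies $[0,a)\cong[0,b)$, see \cite[2.4]{Sh924}. He called $M$ \emph{3-o.r.} (order rigid) if the converse holds in $M$. His main theorem \cite[3.10]{Sh924} says that, under $\diamondsuit_{\aleph_1}$, a countable model has a 3-o.r.\ elementary extension of cardinality $\aleph_1$. He conjectured a positive answer to the first of the following questions, and asked the other two.

\begin{question}[{\cite[3.12(2)]{Sh924}}]\label{q1}
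Does ZFC prove that every model of $\PA$ has a 3-o.r.\ elementary extension?
\end{question}

\begin{question}[{\cite[0.3, 0.5]{Sh924}}]\label{q2}
Can the order type of a non-standard model of $\PA$ determine the model up to isomorphism, or at least determine its theory?
\end{question}

\begin{question}[{\cite[0.2]{Sh924}}]\label{q3}
Which types of pairs $(a,b)$ imply $[0,a)\cong[0,b)$ in $\aleph_1$-saturated models?
\end{question}

Behind Question \ref{q2} is Friedman's problem \cite[Problem 14]{Fr75}, whether all completions of $\PA$ have the same order types of non-standard models; see \cite{BK02,KS06}. Bovykin \cite{Bo04} showed that the order of a resplendent model whose non-standard part has uncountable coinitiality expands to a model of any consistent arithmetical extension of $\PA$. In the other direction, the order of a 3-o.r.\ model determines its addition up to finite errors \cite[2.6]{Sh924}. We know of no later progress on the three questions. The first two are answered by one model.

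\begin{theorem}\label{main}
Let $M$ be a non-standard model of $\PA$ and $\mu\ge\|M\|$. Assume $\mu^{\aleph_0}=\mu$, or else assume $\diamondsuit_S$ for $S=\{\delta<\mu^+:\cf(\delta)=\aleph_0\}$. Then $M$ has a cofinal elementary extension $N$ of cardinality $\mu^+$ such that
\begin{enumerate}
\item[(A)] $N$ is 3-o.r.;
\item[(B)] every model of $\PA$ which is order isomorphic to $N$ is isomorphic to $N$.
\end{enumerate}
\end{theorem}

The choice $\mu=\|M\|^{\aleph_0}$ needs nothing beyond ZFC. The case $\mu=\aleph_0$ of (A) is Shelah's theorem. If $\mu$ is a strong limit cardinal of cofinality $\aleph_0$ and $\diamondsuit_S$ holds, we may start from a special, hence universal, model of cardinality $\mu$. This gives the remaining part of the conjecture, \cite[3.12(1)]{Sh924}, without the square principle assumed there.

\begin{corollary}[ZFC]
1) For non-standard $a,b\in M$, we have $[0,a)\cong[0,b)$ in every elementary extension of $M$ iff $aE^3b$.

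\noindent
2) Every completion of $\PA$ has a non-standard model whose order type is not that of a model of any other completion.
\end{corollary}

For Question \ref{q3} the answer is $E^4$. Let $\covM$ be the least number of meagre sets covering the real line.

\begin{theorem}\label{second}
Let $a,b\in M$ be non-standard.

\noindent
1) If $aE^4b$, and $M$ is $\aleph_1$-saturated or $\|M\|<\covM$, then $[0,a)\cong[0,b)$.

\noindent
2) If $aE^4b$ fails, then $[0,a)\not\cong[0,b)$ in some $\aleph_1$-saturated elementary extension of $M$.
\end{theorem}

So under Martin's axiom no non-standard model of cardinality $<2^{\aleph_0}$ is 3-o.r., and the diamond cannot simply be deleted from \cite[3.10]{Sh924}. For part (2), compare \cite[3.11]{Sh924}, which treats all pairs at once but uses a diamond.

In \S1 we build $N$. In \S2 we prove \ref{main}(A), in \S3 we prove \ref{main}(B), and \S4 is devoted to \ref{second}. From \cite{Sh924} we take the logarithmic measure of size, and the use of a median to keep a cut unfilled (Stage B of the proof of 3.7 there). Diamond is replaced by a form of Shelah's strong black box \cite{Sh309}, proved by a tree argument in the style of \cite{RS87}. Black boxes were used to make isomorphisms definable in \cite{MS93}. The word ``wide'' is borrowed from \cite{Hr12}, and the counting in \ref{uniform} imitates the incompressibility arguments of Kolmogorov complexity. Results of \cite{Sh924} are numbered as in its version of May 2012.

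\begin{convention}
``Model'' means model of $\PA$, and $\|M\|$ is the cardinality of $M$. The letter $n$, with or without decorations, is always a standard number. We write $\log x$ for the integer part of the binary logarithm, with $\log 0=0$, and $\dcl$ for the Skolem hull. Tuples and bounded definable sets are identified with their codes, and $|X|$ is the size of $X$ as computed in the model. Intervals of a model have endpoints. A \emph{distribution} is a coded probability measure with finite support and rational values, all in the sense of the model.
\end{convention}

\section{Constructing the model}

We add elements of two kinds: random members of coded sets, and limits of sequences built from such members. The first definition records what the two kinds have in common.

\begin{definition}
Let $K\prec N$.

\noindent
1) Let $A$ be coded in $K$. An element $z\in A$ is \emph{wide in $A$ over $K$} if it belongs to no $K$-definable $X\subseteq A$ with $|X|/|A|$ infinitesimal.

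\noindent
2) An element $p\in K$ is a \emph{base of $u\in N$ over $K$} if for every $K$-definable set $X\ni u$ there is a distribution $\nu\in\dcl(p)$ with $\nu(X)$ not infinitesimal.
\end{definition}

\begin{claim}\label{basic}
1) If $A\ne\emptyset$ is coded in $K$, some elementary extension of $K$ has an element wide in $A$ over $K$.

\noindent
2) For $i<n$, let $A_i$ be a $K$-definable function whose values are non-empty coded sets. Let $z_i$ be wide in $A_i(z_0,\dots,z_{i-1})$ over a model containing $K\cup\{z_0,\dots,z_{i-1}\}$. Let $\nu$ be the distribution obtained by choosing the coordinates successively and uniformly, according to the functions $A_i$. Then no $K$-definable set containing $(z_0,\dots,z_{n-1})$ has infinitesimal $\nu$-measure.

\noindent
3) An interval $Y$ with $\nu(Y)\ge1/a$ contains one of the \emph{$a$-quantiles}
\[
\min\{v:\nu([0,v])\ge j/a\},\qquad 1\le j\le a .
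\]
Hence, if $p$ is a base of $u$ over $K$, every interval with endpoints in $K$ which contains $u$ meets $\dcl(p)$.

\noindent
4) Let $K\prec K'\prec N$. If $p$ is a base of $u$ over $K'$ and $q$ is a base of $p$ over $K$, then $q$ is a base of $u$ over $K$.
\end{claim}

\begin{proof}
1) By compactness, as finitely many sets of infinitesimal density do not cover $A$.

2) Let $\pi_i$ be the conditional probability of the set, given that the first $i$ coordinates are $z_0,\dots,z_{i-1}$. Then $\pi_n=1$. Suppose $\pi_{i+1}\ge1/n'$. The values of coordinate $i$ which make the conditional probability at least $1/n'$ include $z_i$, so their density is not infinitesimal. Thus $\pi_i$ is not infinitesimal. Conclude by downward induction.

3) Choose $j$ with $\nu([0,\min Y))<j/a\le\nu([0,\max Y])$. For the last statement use a standard $a$.

4) Let $X\ni u$ be $K$-definable, and let $\nu_p(X)\ge1/n$, where $v\mapsto\nu_v$ is a family of distributions definable without parameters. Some $\nu'\in\dcl(q)$ gives the set $\{v:\nu_v(X)\ge1/n\}$ measure at least $1/n'$. The $\nu'$-average of the $\nu_v$ belongs to $\dcl(q)$ and gives $X$ measure at least $1/nn'$.
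\end{proof}

\begin{hypothesis}
Until the end of \S3, $M,\mu,S$ are as in Theorem \ref{main}, and $\lambda=\mu^+$.
\end{hypothesis}

\begin{definition}
Consider $\omega$-sequences $\eta$ of non-empty finite tuples of ordinals $<\lambda$, with the product of the discrete topologies. We say $\eta$ \emph{converges to $\delta$} if all ordinals occurring in $\eta$ are $<\delta$ and the first entries of the tuples $\eta(n)$ increase to $\delta$. A closed set $\cK$ of sequences is \emph{rich} if, for stationarily many $\delta\in S$, some member of $\cK$ converges to $\delta$.
\end{definition}

Suppose that in a non-empty tree of finite sequences the first entries increase, and every node has extensions with arbitrarily large first entries. Closing $\delta$ under a choice of such extensions shows:
\begin{enumerate}
\item[$(*)$] for all $\delta\in S$ in some club, a branch of the tree converges to $\delta$.
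\end{enumerate}

\begin{claim}\label{bb}
There are sets $\cT_\delta$ for $\delta\in S$, whose members we call \emph{traps}, such that:
\begin{enumerate}
\item[(a)] $\cT_\delta$ consists of at most $\mu$ pairs $(P,\eta)$, where $\eta$ converges to $\delta$, and $P\subseteq\delta$ is countable and contains every ordinal occurring in $\eta$;
\item[(b)] if $(P,\eta)\ne(P',\eta')$ are in $\cT_\delta$, then $P\cap P'$ is bounded in $\delta$;
\item[(c)] if $\cK$ is rich and $\cF$ is a countable family of finitary functions on $\lambda$, then for stationarily many $\delta$ there is $(P,\eta)\in\cT_\delta$ with $\eta\in\cK$ and $P$ closed under $\cF$.
\end{enumerate}
\end{claim}

\begin{proof}
First suppose $\eta_\delta$ converges to $\delta$ for each $\delta$ in a stationary set $R$. Call a finite sequence large if it begins $\eta_\delta$ for stationarily many $\delta\in R$. By Fodor's lemma, a large sequence has large extensions with arbitrarily large first entries. So $(*)$ gives:
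\begin{enumerate}
\item[$(**)$] for all $\delta\in S$ in some club, a sequence in the closure of $\{\eta_{\delta'}:\delta'\in R\}$ converges to $\delta$.
\end{enumerate}

Assume $\diamondsuit_S$. At $\delta$ guess the restrictions to $\delta$ of $\cF$ and of the tree of initial segments of members of $\cK$. If the guessed tree has a branch $\eta$ converging to $\delta$, let $\cT_\delta$ contain the single pair $(P,\eta)$, where $P$ is generated from $\eta$ by the guessed functions. Otherwise let $\cT_\delta$ be empty. Then (c) follows from $(**)$.

Now assume $\mu^{\aleph_0}=\mu$. Fix injections $\iota_\alpha:\alpha\to\mu$ for $\alpha<\lambda$. The \emph{pattern} of $(P,\eta)$ consists of $P\cap\mu$, the order type of $P$, and the image of $\eta$ under the collapse of $P$. There are at most $\mu$ patterns $\tau$; choose pairwise disjoint stationary sets $S_\tau\subseteq S$. For $\delta\in S_\tau$ let $\cT_\delta$ consist of all pairs as in (a) which have pattern $\tau$ and are such that $P$ is closed under $(\alpha,\beta)\mapsto\iota_\alpha(\beta)$ and $(\alpha,i)\mapsto\iota_\alpha^{-1}(i)$. For other $\delta$ let it be empty. If $\alpha\in P$ then $P\cap\alpha=\iota_\alpha^{-1}[P\cap\mu]$. So two traps at $\delta$ with unbounded intersection have the same $P$, and then the same $\eta$. This proves (b).

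For (c), add these two functions to $\cF$, and let $P(\eta)$ be generated from $\eta$ by $\cF$. The \emph{diagram} of $\eta$ records the lengths of its tuples, the order between the values of all $\cF$-terms in its entries, and those values which are $<\mu$. There are at most $\mu$ diagrams. Having a given diagram is a closed condition, and the diagram determines the pattern of $(P(\eta),\eta)$. Choose $\eta_\delta\in\cK$ converging to $\delta$, for $\delta$ in a stationary set, all with the same diagram. Let $\tau$ be their pattern. Now apply $(**)$ at ordinals $\delta\in S_\tau$ closed under $\cF$.
\end{proof}

\begin{definition}
Let $\langle N_\alpha\rangle$ be a continuous elementary chain whose universes are subsets of $\lambda$.

\noindent
1) A \emph{ladder} is a sequence $\langle(t_n,b_n):n<\omega\rangle$ such that the ordinals $t_n$ increase, $b_n\in N_{t_n+1}$, and $b_{n+1}$ is wide over $N_{t_{n+1}}$ in some set whose code belongs to $\dcl(b_0,\dots,b_n)$. We call $t_n$ the \emph{stage} of $b_n$.

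\noindent
2) A sequence $\eta$ with $\eta(n)=(t_n,b_n,w_n,\dots)$ is \emph{admissible} if $\langle(t_n,b_n)\rangle$ is a ladder, and the $w_n$ belong to $\dcl\{b_i:i<\omega\}$ and have a common upper bound in $M$. Later entries of the tuples are unrestricted. A trap $(P,\eta)$ is \emph{active} if $\eta$ is admissible.
\end{definition}

Whether a trap in $\cT_\delta$ is active depends only on the chain up to $\delta$.

\begin{construction}
Fix a non-principal ultrafilter $U$ on $\omega$. We build a continuous elementary chain $\langle N_\alpha:\alpha<\lambda\rangle$ with $N_0=M$. Each universe is taken to be a bounded subset of $\lambda$.
\begin{enumerate}
\item[(a)] If $\alpha\notin S$, let $N_{\alpha+1}=\dcl(N_\alpha\cup\{z\})$, where $z$ is wide over $N_\alpha$ in a set $A_\alpha$ coded in $N_\alpha$. By bookkeeping, every non-empty set coded in some model of the chain is $A_\alpha$ for unboundedly many $\alpha$.
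\item[(b)] If $\delta\in S$, each active trap in $\cT_\delta$ has a \emph{limit}, the element $\langle w_n:n<\omega\rangle/U$ of the ultrapower $N_\delta^\omega/U$. Let $N_{\delta+1}$ be the Skolem hull of $N_\delta$ and all these limits.
\end{enumerate}
Put $N=\bigcup_{\alpha<\lambda}N_\alpha$. Then $\|N\|=\lambda$. As all generators are bounded, $M$ is cofinal in $N$.
\end{construction}

\begin{observation}\label{merge}
Let finitely many active traps from $\cT_\delta$ and an element $p\in N_\delta$ be given. By \ref{bb}(b), for every large enough $\gamma<\delta$ the following holds: $p\in N_\gamma$; the ladders of these traps begin below $\gamma$; and a stage $\ge\gamma$ of one of them is not in the set $P$ of any other. We then say that $\gamma$ \emph{separates} them.

If $\gamma$ is also a successor, the ladders can be \emph{merged} into one ladder. Its first member $b_0\in N_\gamma$ codes $p$ and all members of stage $<\gamma$. The other members follow in the order of their stages.
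\end{observation}

\begin{claim}\label{structure}
1) If $\beta\notin S$, every $u\in N$ has a base over $N_\beta$.

\noindent
2) Let $\delta\in S$ and $u\in N$. There are $p\in N_\delta$ and finitely many active traps in $\cT_\delta$, with sequences $\langle w^i_m:m<\omega\rangle$ for $i<n$, such that every interval which contains $u$ and has endpoints in $N_\delta$ meets $\dcl(p,w^0_m,\dots,w^{n-1}_m)$ for infinitely many $m<\omega$.

\noindent
3) There is a countable family $\cF_0$ of functions on $\lambda$ with the following property. Suppose $P$ is closed under $\cF_0$, $t<\sup P$ and $t\notin P$. Let $z\in N_{t+1}$ be wide in $A$ over $N_t$, and let $e\in N_t$ be non-standard. Then every subset of $A$ which contains $z$ and is definable over $N_t\cup(P\cap N)$ has size $>|A|/e$.
\end{claim}

\begin{proof}
1) We use induction on the least $\alpha$ with $u\in N_\alpha$. If $\alpha\le\beta$, then $u$ is its own base. Otherwise $\alpha=\alpha'+1$ with $\alpha'\ge\beta$. By \ref{basic}(4) it is enough to find a base of $u$ over some $N_\gamma$ with $\beta\le\gamma<\alpha$.

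If $\alpha'\notin S$, write $u=\sigma(c,z)$ with $c\in N_{\alpha'}$ and $z$ the new wide element. Then $(c,A_{\alpha'})$ is a base over $N_{\alpha'}$.

If $\alpha'=\delta\in S$, then $\beta<\delta$. Write $u=\sigma(p,\bar w)$ with $p\in N_\delta$ and $\bar w$ a tuple of limits. Merge the corresponding ladders at some $\gamma\ge\beta$, obtaining $b_0,b_1,\dots$. If an $N_\gamma$-definable set $X$ contains $u$, then by \L o\'s's theorem it contains some $\sigma(p,\bar w_m)$. This element is a definable function of some $b_0,\dots,b_n$. By \ref{basic}(2), a distribution in $\dcl(b_0)$ gives $X$ non-infinitesimal measure. So $b_0$ is a base over $N_\gamma$.

2) Take a base of $u$ over $N_{\delta+1}$, and write it as a function of some $p\in N_\delta$ and finitely many limits. Apply \ref{basic}(3) and \L o\'s's theorem.

3) Put in $\cF_0$ the ordinal predecessor function; functions listing a cofinal $\omega$-sequence in each member of $S$; the pairing function of $N$; the map $u\mapsto\min\{\alpha:u\in N_\alpha\}$; and a function choosing a base of $u$ over $N_\beta$ for $\beta\notin S$. Then $\beta=\min(P\setminus t)$ is a limit ordinal, $\beta>t$ and $\beta\notin S$. Also $P\cap N_\beta\subseteq N_t$.

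Suppose $z\in X_u$ and $|X_u|\le|A|/e$, where $u\in P\cap N$ and $v\mapsto X_v\subseteq A$ is definable over $N_t$. We may assume $|X_v|\le|A|/e$ for all $v$. Now $u$ has a base over $N_\beta$ which lies in $N_t$, and $z\in N_\beta$. So $\nu\{v:z\in X_v\}\ge1/n$ for some $n$ and some distribution $\nu\in N_t$. The set of members of $A$ which satisfy this inequality in place of $z$ is $N_t$-definable. By double counting its size is at most $n|A|/e$. This contradicts the wideness of $z$.
\end{proof}

\section{The order is rigid}

Here we prove Theorem \ref{main}(A).

\begin{discussion}
Suppose an isomorphism $F$ shrinks logarithmic size. We choose a random nested sequence of intervals on which it keeps doing so. One trap adds a point $x$ in all the intervals. The presence of $F(x)$ then shows that points of the image intervals can be computed from a ladder. This lets a second trap add a point $y$ in all the images of another such sequence. But $y$ has too few digits to produce $F^{-1}(y)$.
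\end{discussion}

\begin{theorem}\label{rigid}
$N$ is 3-o.r.
\end{theorem}

\begin{proof}
Suppose $b<a$ are non-standard and not $E^3$-equivalent, and let $F:[0,a)\to[0,b)$ be an order isomorphism. Let $\ell=\log a$. For a non-empty coded set $X\subseteq[0,a)$ put $\xi(X)=\st(\log|X|/\ell)$, where $\st$ is the standard part. Thus $\xi([0,b))<1$.

\stage{A} A \emph{play} consists of ordinals $t_n$, elements $z_n$, standard rationals $r_n>0$ and intervals $J_n$, chosen as follows. We write $\ell_n=\lfloor r_n\ell\rfloor$ and $\rho_n=\xi(F[J_n])$, and we maintain $|J_n|=2^{\ell_n}$ and $\rho_n<r_n$. Start with $r_0=1$, $J_0=[0,2^\ell)$ and $z_0=\ell\in N_{t_0}$. Then:
\begin{enumerate}
\item[(a)] $r_{n+1}$ is the first rational, in a fixed enumeration, with
\[
\rho_n<r_{n+1}<\min\{r_n,\rho_n+2^{-n}\};
\]
\item[(b)] $t_{n+1}>t_n$, and $N_{t_{n+1}}$ contains the endpoints of $F[J_n]$;
\item[(c)] $z_{n+1}\in N_{t_{n+1}+1}$ is wide in $[0,2^{\ell_n-\ell_{n+1}})$ over $N_{t_{n+1}}$;
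\item[(d)] $J_{n+1}$ is piece number $z_{n+1}$ in the division of $J_n$ into intervals of size $2^{\ell_{n+1}}$.
\end{enumerate}
Indeed $\rho_{n+1}\le\rho_n<r_{n+1}$. The pairs $(t_n,z_n)$ determine the play and form a ladder, and $J_n\in\dcl(z_0,\dots,z_n)$.

Put $s_n=\max\{0,r_{n+1}-2^{-n}\}$. By (a):
\begin{enumerate}
\item[$(*)_1$] $r_n,\rho_n,s_n$ tend to one real number, and for each $n$ either $s_n=0$ or $s_n<\rho_n$.
\end{enumerate}

\stage{B} Let $\cK$ be the set of sequences with $n$-th term $(t'_n,b'_n,y_n,t_n,z_n,i_n)$ such that:
\begin{itemize}
\item $\langle(t'_n,b'_n)\rangle$ is a ladder and $\langle(t_n,z_n)\rangle$ is a play;
\item $i_n<\omega$, $t_n\le t'_{i_n}$ and $t'_n\le t_{i_n}$;
\item $y_n\in F[J_n]\cap\dcl(b'_0,\dots,b'_{i_n})$, and $2^{\lfloor s_n\ell\rfloor}$ divides $y_n$.
\end{itemize}
This is a closed set of admissible sequences. We claim:
\begin{enumerate}
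\item[$(*)_2$] $\cK$ is rich.
\end{enumerate}
[Why? The sequences $\langle(t_n,z_n,\min J_n)\rangle$ coming from plays are admissible, and form a rich set by $(*)$ of \S1. So for stationarily many $\delta$ one of them belongs to an active trap in $\cT_\delta$. We may assume that the universe of $N_\delta$ is a subset of $\delta$. The limit $x$ of this trap lies in every $J_n$. So $F(x)$ lies in every $F[J_n]$, and these intervals have endpoints in $N_\delta$.

Apply \ref{structure}(2) to $F(x)$, adding $\ell$ to $p$ and our trap to the list, and merge the ladders. We get a ladder $\langle(t'_n,b'_n)\rangle$ with stages cofinal in $\delta$, whose Skolem hull contains $\ell$ and meets every $F[J_n]$. By $(*)_1$, a point of $F[J_n]$ can be rounded up or down to a multiple of $2^{\lfloor s_n\ell\rfloor}$ within $F[J_n]$. This gives $y_n$. Taking the $i_n$ large enough, we have a member of $\cK$ converging to $\delta$.]

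\stage{C} By $(*)_2$ there is an active trap $(P,\eta)\in\cT_\delta$ with $\eta\in\cK$. We use the notation of Stage B for its entries. Note that the $t_n$ belong to $P$ and are cofinal in $\delta$. The limit $y$ of the trap lies in every $F[J_n]$, so $F^{-1}(y)$ lies in every $J_n$.

By \ref{structure}(2) there are $p\in N_\delta$ and finitely many other active traps, with sequences $\bar w_m$, such that each $J_n$ meets $\dcl(p,y_m,\bar w_m)$ for infinitely many $m$. Choose $k<\omega$ so that $\gamma=t_{k+1}$ separates all these traps, ours included. As $\rho_k<r_k$, by $(*)_1$ we can choose $n>k$ and then $m>k$ so that
\[
\rho_k-s_m<r_k-r_n\qquad\text{and}\qquad J_n\cap\dcl(p,y_m,\bar w_m)\ne\emptyset .
\]
Let $Y$ be the set of multiples of $2^{\lfloor s_m\ell\rfloor}$ in $F[J_k]$. It is coded in $N_\gamma$, it contains $y_m$, and $\xi(Y)\le\rho_k-s_m$. Thus $J_n$ contains $\sigma(y_m,\bar b)$, where $\sigma$ is definable over $N_\gamma$, and $\bar b$ lists the members of the other ladders from stage $\gamma$ up to some stage below $\delta$.

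Apply \ref{basic}(2) over $N_\gamma$ to $z_{k+1},\dots,z_n$ and $\bar b$, listed by their stages, which are distinct. Under the resulting distribution, the interval determined by the $z$-coordinates is uniform among the $2^{\ell_k-\ell_n}$ pieces of $J_k$. It is independent of the $\bar b$-coordinates. So the probability that it meets $\sigma[Y\times\{\bar b\}]$ is at most $|Y|\,2^{\ell_n-\ell_k}$, which is infinitesimal. This event is definable over $N_\gamma$ and holds for the actual tuple, contradicting \ref{basic}(2).
\end{proof}

\section{Recovering the model from its order}

Here we prove Theorem \ref{main}(B). Let $N'$ be a model which is order isomorphic to $N$. We first match the two models so that they agree roughly on the lengths of intervals. Next we show that monotone functions of $N'$ can be approximated in $N$ one argument at a time (\ref{pointwise}), and then by a single definable function (\ref{uniform}). The isomorphism is read off from these approximations.

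\begin{definition}
Write $u\lesssim v$ if $u\le v+n$ for some $n$, and $u\sim v$ if $u\lesssim v\lesssim u$. These relations depend only on the order. The \emph{scale} of $a$ is $\scl(a)=\log\log a$, and $\scl(x,y)$ is the scale of the distance between $x$ and $y$. We write $\scl'$ for scales computed in $N'$.
\end{definition}

The next claim is a variant of the argument for \cite[2.6]{Sh924}.

\begin{claim}\label{scales}
We may assume that $N$ and $N'$ have the same universe and the same order, and that $\scl(x,y)\sim\scl'(x,y)$ for all $x,y$.
\end{claim}

\begin{proof}
Let $f:N\to N'$ be an order isomorphism, and let $a$ be non-standard and $n\ge1$. In either model, the segment below an $n$-th power is the $n$-th lexicographic power of the segment below its base. So $f^{-1}(f(a)^n)\,E^3\,a^n$ by Theorem \ref{rigid}. It follows that $f$ maps the $E^4$-classes of $N$ onto those of $N'$.

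In any model, $\scl$ induces an order isomorphism from the $E^4$-classes onto the non-standard $\sim$-classes, and each of the latter has order type $\mathbb Z$. So there is an order isomorphism $\pi:N\to N'$ with $\scl'(f(a))\sim\pi(\scl(a))$ for all $a$.

If $x<y$, then $[0,y-x)\cong[0,\pi(y)-\pi(x))$. By \ref{rigid} again, $y-x$ and $f^{-1}(\pi(y)-\pi(x))$ are $E^3$-equivalent or both standard. Hence $\scl'(\pi(x),\pi(y))\sim\pi(\scl(x,y))$. Identify the two orders by $\pi$.
\end{proof}

From now on, operations and definability refer to $N$ unless we mention $N'$. Adding or subtracting a standard number means the same in both models. Subtraction is truncated at $0$.

\begin{definition}
Let $G$ be non-decreasing and definable in $N'$.

\noindent
1) Put $G\langle k\rangle=\bigcup_n[G(k-n)-n,\,G(k+n)+n]$.

\noindent
2) If $G(k)\ge k$ for all $k$, define $\widehat G$ in $N'$, using binary expansions, by
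\[
\widehat G\Bigl(\sum_jx_j2^j\Bigr)=\sum_jx_j\,4^{\,j+2^{G(\log j)}} .
\]
\end{definition}

The function $\widehat G$ is strictly increasing. For any strictly increasing $H$ definable in $N'$ we have $H(k)\ge k$ and $H\langle k\rangle=\bigcup_n[H(k-n),H(k+n)]$. So we may iterate the operation. Roughly, $\widehat G$ turns distances of scale $k$ into distances of scale $G(k)$. Because of carries the precise statement is as follows.

\begin{claim}\label{modulus}
1) If $x_0<x_1$, then $\scl(\widehat G(x_0),\widehat G(x_1))\gtrsim G(\scl(x_0,x_1)-n)$ for some $n$.

\noindent
2) If $x_0<x_1<x_2$, then $\scl(\widehat G(x_i),\widehat G(x_{i+1}))\lesssim G(\scl(x_0,x_2)+n)$ for some $i<2$ and some $n$.

\noindent
3) Let $J_0<J_1<J_2<J_3$ be intervals such that the three gaps between them, and their total span, all have scale $\sim k$. If $\widehat G(\min J_i)\le u_i\le\widehat G(\max J_i)$ for $i<4$, then
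\[
\min\{\scl(u_0,u_1),\scl(u_2,u_3)\}\in G\langle k\rangle .
\]
\end{claim}

\begin{proof}
By \ref{scales} we may compute in $N'$. Let $j_i$ be the highest binary digit at which $x_i$ and $x_{i+1}$ differ. Then $\widehat G(x_{i+1})-\widehat G(x_i)$ is within a factor $2$ of $4^{\,j_i+2^{G(\log j_i)}}$, so its scale is $\sim G(\log j_i)$.

Part (1) follows because $x_1-x_0<2^{j_0+1}$. The interval $(x_i,x_{i+1}]$ contains a multiple of $2^{j_i}$. Hence $x_2-x_0>2^{\min\{j_0,j_1\}}$, which gives (2). In (3), the lower bound is (1) applied to the gaps. The upper bound is (2) applied to $\min J_0<\max J_1<\max J_3$.
\end{proof}

Fix a non-standard $e\in N$. We allow small numbers as free parameters by putting
\[
\cl(B)=\dcl\bigl(B\cup\{j: j\le e^n\text{ for some }n\}\bigr).
\]

\begin{observation}\label{remove}
Let $z\in A$, where the code of $A$ is in $\dcl(c)$, and let the interval $Y$ meet $\cl(c,z)$. Suppose that every subset of $A$ which contains $z$ and is definable from $c$, $e$ and the endpoints of $Y$ has size $\ge|A|/e$. Then $Y$ meets $\cl(c)$.
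\end{observation}

\begin{proof}
Let $\sigma(c,e,z,j)\in Y$ with $j<e^n$. Choose $(z',j')$ uniformly in $A\times[0,e^n)$. Then $\sigma(c,e,z',j')\in Y$ with probability at least $e^{-n-1}$. So $Y$ contains an $e^{n+1}$-quantile of this distribution, and these quantiles lie in $\cl(c)$.
\end{proof}

\begin{definition}
Let a non-standard $D\in N$ be given. A \emph{position} is a pair $(x,k)$ with $k>D^n$ for all $n$. Put $J(x,k)=[x,x+2^{2^k}]$. We say that $(x',k')$ \emph{follows $(x,k)$ at stage $t$} if $x,k,D\in N_t$, and $(x',k')\in N_{t+1}$ is wide in $J(x,k)\times[0,k)$ over $N_t$.
\end{definition}

In this case $k/D<k'<k$. So $(x',k')$ is a position, and by wideness $J(x',k')\subseteq J(x,k)$.

\begin{claim}\label{local}
Let $g:N\to N$ be any non-decreasing function, and write $Y(x,k)=[g(x),g(x+2^{2^k})]$. There are a position $(x_*,k_*)$ and an ordinal $\gamma<\lambda$ such that $Y(x,k)$ meets $\cl(N_\gamma,x,k)$ whenever $(x,k)$ follows $(x_*,k_*)$ at some stage $t\ge\gamma$.
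\end{claim}

\begin{proof}
Suppose not. Consider the sequences with $n$-th term $(t_n,b_n,x_n,\gamma_n)$, where $b_n=(x_n,k_n)$ is a position, $b_0,e,D\in N_{t_0}$, and:
\begin{enumerate}
\item[(a)] $t_n<\gamma_n\le t_{n+1}$, and $N_{\gamma_n}$ contains the endpoints of $Y(b_n)$;
\item[(b)] $b_{n+1}$ follows $b_n$ at stage $t_{n+1}$;
\item[(c)] $Y(b_{n+1})$ does not meet $\cl(N_{\gamma_n},b_{n+1})$.
\end{enumerate}
They are admissible. By our assumption and $(*)$ of \S1, they form a rich set. So one of them belongs to an active trap $(P,\eta)\in\cT_\delta$, with $P$ closed under $\cF_0$ and under the two functions giving the endpoints of $Y(b)$. The limit $x$ of this trap lies in every $J(b_n)$, so $g(x)$ lies in every $Y(b_n)$.

Apply \ref{structure}(2) to $g(x)$, and choose $n$ so that $\gamma_n$ separates our trap and the traps obtained. Then $Y=Y(b_{n+1})$ meets
\[
\dcl(c,b_{n+1},\dots,b_m,\bar b)
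\]
for some $m>n$. Here $\bar b$ lists the members of the other ladders from stage $\gamma_n$ up to some stage below $\delta$, and $c\in N_{\gamma_n}$ codes, among other things, their earlier members.

We remove the members of $\bar b$ by \ref{remove}, in decreasing order of their stages. When we reach the member of stage $t$, we have $t\notin P$. Moreover $c$, $e$ and the remaining members of $\bar b$ are in $N_t$, while the $b_i$ and the endpoints of $Y$ are in $P$. So \ref{structure}(3) gives the hypothesis of \ref{remove}.

Next we remove $b_m,\dots,b_{n+2}$ in the same way. This is possible since each of them is wide over a model containing $Y$ and the parameters which remain. Thus $Y$ meets $\cl(c,b_{n+1})$, contradicting (c).
\end{proof}

\begin{claim}\label{pointwise}
Let $G$ be non-decreasing and definable in $N'$, and let $d\in N$. For some $\gamma<\lambda$, the set $G\langle w\rangle$ meets $\cl(N_\gamma,w)$ for every $w\le d$.
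\end{claim}

\begin{proof}
We may assume that $d$ is non-standard. Standard $w$ are covered by putting $G(0)$ in $N_\gamma$.

First suppose $G(k)\ge k$ for all $k$. Let $H=\widehat G$, and apply \ref{local} to $g=\widehat H$ and $D=2^{2^d}$. Increase $\gamma$ so that $x_*,k_*,D,e\in N_\gamma$. Let $w\le d$ be non-standard and put $v=2^{2^w}$. Choose $t\ge\gamma$ such that $N_t$ contains $w$ and all the $G(w\pm n)$, and such that some $(x,k)$ follows $(x_*,k_*)$ at stage $t$. For $i,j<4$ put
\[
k_i=k+iv,\qquad x_{ij}=x+2j\cdot2^{2^{k_i}} .
\]
The ratio $D/k_*$ is infinitesimal and $(x,k)$ is wide. Hence $k_i<k_*$, and then $x_{ij}\in J(x_*,k_*)$. As $(x_{ij},k_i)$ is the image of $(x,k)$ under an $N_t$-definable injection, it too follows $(x_*,k_*)$ at stage $t$. So there are points
\[
u_{ij}\in Y(x_{ij},k_i)\cap\cl(N_\gamma,w,x,k).
\]
By \ref{modulus}(3) for $H$, the element $s_i=\min\{\scl(u_{i0},u_{i1}),\scl(u_{i2},u_{i3})\}$ lies in $H\langle k_i\rangle$. Thus for some $n$ we have $\widehat G(k_i-n)\le s_i\le\widehat G(k_i+n)$ for all $i<4$. The intervals $[k_i-n,k_i+n]$ have gaps and span of scale $\sim w$. By \ref{modulus}(3) for $G$,
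\[
\min\{\scl(s_0,s_1),\scl(s_2,s_3)\}\in G\langle w\rangle\cap\cl(N_\gamma,w,x,k).
\]
This point lies in a subinterval of $G\langle w\rangle$ with endpoints in $N_t$. Since $(x,k)$ is wide over $N_t$, we can remove it by \ref{remove}.

For general $G$, let $d_1=2d$, and define in $N'$
\[
G_1(w)=\max\{w,\ d_1+2^{2^{G(w)}}\}.
\]
The first case applies to $G_1$. If $w\le d$ and $u\in G_1\langle w\rangle$, then $\scl(d_1,u)\in G\langle w\rangle$ by \ref{scales}. So it is enough to put $d_1$ in $N_\gamma$.
\end{proof}

\begin{mc}\label{uniform}
Let $H$ be strictly increasing and definable in $N'$, and let $d\ge e$. There is a function $\widetilde H$ definable in $N$ such that
\[
H(k-e)\le\widetilde H(k)\le H(k+e)\qquad\text{for }2e\le k<d .
\]
\end{mc}

\begin{proof}
The plan is to express the image of one random point under $\widehat H$ by a function $\sigma$ of $N$. Counting the values of $\sigma$ near this image then reveals $H$ at all scales simultaneously.

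\stage{A} Let $g=\widehat H$, let $\check g(y)=\max\{x:g(x)\le y\}$, and let $a=2^{2^{d+1}}$. Choose $\gamma$ with $a,e\in N_\gamma$ which satisfies \ref{pointwise} for both $g$ and $\check g$, on arguments up to $g(2a)+2^{2^{H(d)+1}}$. Let $x$ be wide in $[0,a)$ over $N_\gamma$. Then $x+e$ is wide as well.

Choose points of $g\langle x\rangle\cap\cl(N_\gamma,x)$ and of $g\langle x+e\rangle\cap\cl(N_\gamma,x+e)$. Apply \ref{modulus}(2) to $x-n<x+n<x+e+n$, for a large enough $n$. Replacing $x$ by $x+e$ if necessary, we obtain
\begin{enumerate}
\item[$(*)_1$] a point $y\in g\langle x\rangle\cap\cl(N_\gamma,x)$ with $\scl(y,g(x))\le H(e)$.
\end{enumerate}
Write $y=\sigma(x,j)$, where $\sigma$ is definable over $N_\gamma$ and $j<e^{n_0}$. Put $B=[0,a)\times[0,e^{n_0})$, and for $t\in N$ let
\[
C(t)=\bigl|\{(x',j')\in B:\scl(\sigma(x',j'),y)\le t\}\bigr|,\qquad\tau(t)=\scl(C(t)).
\]
The function $\tau$ is non-decreasing and definable in $N$. We shall use:
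\begin{enumerate}
\item[$(*)_2$] if $r\in N$ and $r\ge e$, then $x$ lies in no set which is definable over $N_\gamma\cup\{r\}$ and has size at most $ae^n/2^{2^{r-1}}$.
\end{enumerate}
[Why? Fix $n$ and the formula, with its parameters from $N_\gamma$. Take the union, over all $r\ge e$, of those sets it defines which satisfy the bound. This union is definable over $N_\gamma$, and its size is an infinitesimal fraction of $a$.]

\stage{B} If $e\le k\le d$, then $\tau(H(k+n))\ge k-1$ for some $n$.

Let $q=2^{2^k}$, and let $x_0$ be the largest multiple of $q$ with $x_0\le x$. As $q\le\sqrt a$, wideness gives $2q\le x_0\le a-3q$. By \ref{modulus}(2), $g$ maps one of $[x_0-2q,x]$ and $[x,x_0+3q]$ into an interval of scale $\le H(k+n_1)$, for some $n_1$. Accordingly let $x^*$ be $x_0-q$ or $x_0+2q$. Choose $y^*\in g\langle x^*\rangle\cap\cl(N_\gamma,x^*)$. By $(*)_1$ we have $\scl(y^*,y)\lesssim H(k+n_1)$.

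List $B$ by increasing distance of $\sigma(x',j')$ from $y^*$, breaking ties lexicographically. For a suitable $n$, all pairs up to and including $(x,j)$ are counted in $C(H(k+n))$.

Suppose $C(H(k+n))\le2^{2^{k-1}}$. Then $x$ can be specified, over $N_\gamma\cup\{k\}$, by three choices. The first is $x^*$, one of $a/q$ multiples of $q$. The second is a number below some $e^{n_2}$, which gives $y^*$. The third is one of the first $2^{2^{k-1}}$ places in the list. So $x$ lies in a set definable over $N_\gamma\cup\{k\}$ of size at most $ae^{n_2}/2^{2^{k-1}}$. This contradicts $(*)_2$.

\stage{C} If $e\le k\le d$, then $\tau(H(k))\lesssim k$.

Otherwise $r=\tau(H(k))$ exceeds $k$ by a non-standard amount. Let $q=2^{2^r}$, so $q\le C(H(k))\le|B|$. Consider the distribution of $\sigma$ on $B$. By \ref{basic}(3), one of its $\lceil|B|/q\rceil$-quantiles $y'$ satisfies $\scl(y',y)\le H(k)$. By $(*)_1$ we have $\scl(y',g(x))\lesssim H(k)$.

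Choose $x'\in\check g\langle y'\rangle\cap\cl(N_\gamma,y')$. Since $g$ is strictly increasing, $x'\sim\check g(y')$. One of $\check g(y')$ and $\check g(y')+1$ has its $g$-image between $y'$ and $g(x)$. So \ref{modulus}(1) gives $\scl(x',x)\lesssim k$. In particular the distance from $x'$ to $x$ is less than $2^{2^{r-1}}$.

Thus $x$ can be specified, over $N_\gamma\cup\{r\}$, by one of at most $2ae^{n_0}/q$ quantiles, a number below some $e^{n_1}$, and one of at most $2\cdot2^{2^{r-1}}$ displacements. This again contradicts $(*)_2$.

\stage{D} Let $\widetilde H(k)$ be the least $t$ with $\tau(t)\ge k$, or $0$ if there is none. Let $2e\le k<d$. Stage B for $k+1$ gives $\tau(H(k+e))\ge k$. Stage C for $k-e$ gives $\tau(H(k-e))<k$. So $\widetilde H$ is as required.
\end{proof}

\begin{theorem}
$N'$ is isomorphic to $N$.
\end{theorem}

\begin{proof}
Choose $e'$ and $c$ such that $\scl(e')-\scl(e)$ and $\scl(c)-\scl(e')$ are non-standard. Call $x,y$ \emph{close} if $\scl(x,y)\lesssim\scl(e)$. This is a convex equivalence relation, and by \ref{scales} it can be computed in either model. In $N'$ let $p_u=(2u+1)c$. Points close to the same $p_u$ are at distance less than $e'$. Points close to different ones are at distance greater than $e'$.
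\begin{enumerate}
\item[$(*)_1$] For every $u_*$, some set $Z$ coded in $N$ consists of exactly one point close to $p_u$ for each $u\le u_*$.
\end{enumerate}
[Why? In $N'$ let $H(k)=k+c\cdot|\{u:p_u\le k\}|$. Take $\widetilde H$ from \ref{uniform} with $d=p_{u_*+1}$, and define in $N$
\[
Z_0=\{k\in[p_0-2e,\,p_{u_*}]:\widetilde H(k+3e)>\widetilde H(k)+e'\}.
\]
If $k$ is close to no $p_u$, then $H$ acts on $[k-e,k+4e]$ as a translation of $N'$. So $\widetilde H(k)$ and $\widetilde H(k+3e)$ are close, and $k\notin Z_0$. If $k=p_u-\lfloor3e/2\rfloor$ with $u\le u_*$, then $H$ has a jump between $k+e$ and $k+2e$, so $k\in Z_0$. Now delete from $Z_0$ every point which has another point of $Z_0$ less than $e'$ below it.]

Let $h(u)$ be the number, computed in $N$, of points of $Z$ below the one close to $p_u$. This does not depend on $Z$ or on $u_*\ge u$. Indeed, ``at distance less than $e'$'' defines in $N$ a bijection between the relevant parts of any two such sets. So $h$ is an order isomorphism from $N'$ onto an initial segment of $N$. By Theorem \ref{rigid} we have $h(u)E^3u$ for non-standard $u$. Hence the range of $h$ is cofinal, and so it is all of $N$.
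\begin{enumerate}
\item[$(*)_2$] If $s$ is strictly increasing and definable in $N'$, then $hsh^{-1}$ is definable in $N$ on each bounded interval.
\end{enumerate}
[Why? In $N'$ let $H(k)=k+2c(s(u)-u)$ for $2uc\le k<(2u+2)c$. This function is strictly increasing, and it maps points close to $p_u$ to points close to $p_{s(u)}$. For $u$ in a bounded range and $d$ large, the same is true of $\widetilde H$. Take $Z$ as in $(*)_1$ with $u_*$ large. Then $hsh^{-1}(i)$ is the index of the unique point of $Z$ within $e'$ of the $\widetilde H$-image of the point of index $i$.]

Fix $b$, and let $s(u)=u+b$ in $N'$. The function $hsh^{-1}$ takes the value $h(b)$ at $0$ and commutes with the successor function. By $(*)_2$ and induction in $N$, it is $i\mapsto i+h(b)$. So $h$ preserves addition.

Finally let $b>0$ and $s(u)=ub$ in $N'$. Now $hsh^{-1}$ vanishes at $0$ and, as $h$ is additive, increases by $h(b)$ at each step. By $(*)_2$ and induction in $N$, it is $i\mapsto i\cdot h(b)$. So $h$ preserves multiplication.
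\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Saturated models and small models}

Here we prove Theorem \ref{second}. We begin with an observation which also answers \cite[2.3]{Sh924}.

\begin{observation}\label{convex}
In any model, if $a\le b\le c$ and $[0,a)\cong[0,c)$, then $[0,a)\cong[0,b)$.
\end{observation}

\begin{proof}
The order $[0,b)$ is isomorphic to an initial segment of $[0,a)$, and $[0,a)$ is isomorphic to the final segment $[b-a,b)$ of $[0,b)$. By Lindenbaum's theorem (see \cite[Ch.~1]{Ro82}), two linear orders so related are isomorphic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}(1)]
Fix a non-standard $a$. Let $G$ be the ordered group of the integers $z$ of $M$, positive or negative, such that $|z|<a^n$ for some $n$. Put $\xi(z)=\st(\log|z|/\log a)$. Write $G_{\le r}$ and $G_{<r}$ for the convex subgroups defined by $\xi\le r$ and $\xi<r$. Then $V=G/G_{\le0}$ is an ordered $\bbQ$-vector space. On it $\xi$ is a convex valuation, with a set of values $\Gamma\subseteq(0,\infty)$. Division with remainder shows:
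\begin{enumerate}
\item[$(*)$] if $c>0$ and $\xi(c)=q$, then multiplication by $c$ induces isomorphisms of ordered groups
\[
G_{\le r}/G_{<r}\cong G_{\le r+q}/G_{<r+q},\qquad G_{<s}/G_{\le r}\cong G_{<s+q}/G_{\le r+q}\qquad(0<r<s).
\]
\end{enumerate}
It suffices to find an automorphism of the ordered group $V$ which sends elements of value $1$ to elements of value $2$. Choosing coset representatives lifts it to an order automorphism of $G$ fixing $0$. So $[0,a)\cong[0,a')$ for some $a'$ with $\xi(a')=2$. Since $a$ is arbitrary we can iterate, and \ref{convex} finishes the proof.

\medskip\noindent\underline{Case 1}: $M$ is $\aleph_1$-saturated.

Then $\Gamma=(0,\infty)$. Every nest of balls $\{y:\xi(x-y)\le r\}$ has a countable cofinal subnest, so it has non-empty intersection by saturation. A valued vector space with this property is isomorphic, by a map inducing the identity on its values and components, to the Hahn product of its components \cite[Ch.~0]{Ku00}. For the parallel representation of Robinson's asymptotic field see \cite{TW}. The order of $V$ corresponds to the lexicographic order. By $(*)$ the components $G_{\le r}/G_{<r}$ are all isomorphic as ordered groups. So the map $r\mapsto2r$ of the index set induces the required automorphism.

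\medskip\noindent\underline{Case 2}: $\|M\|<\covM$.

Well order a basis $\langle x_\alpha\rangle$ of $V$, and let $V_\alpha$ be the span of the vectors before $x_\alpha$. Put $r_\alpha=\inf\{\xi(x_\alpha-y):y\in V_\alpha\}$. Let $R$ consist of $\Gamma$ and the positive $r_\alpha$. Choose a real $\theta\notin R+\bbQ$.

Consider the increasing partial functions on $(0,\infty)$ which are finite unions of rational translations of open intervals. We require the endpoints to lie in $\{0\}\cup(\theta+\bbQ)$, and the closures of the intervals to be disjoint, both in the domain and in the range. Start with such a function which is the identity on an interval $(0,\theta_0)$ and is translation by $1$ on an interval around $1$. Order its extensions by adding intervals. This partial order is countable. Any $r\in R$ can be added to the domain, or to the range, by using a short enough interval.

A filter meets any given family of fewer than $\covM$ dense subsets of a countable partial order \cite{BJ95}. So we get families $\cU,\cU'$ of disjoint open intervals, each covering $R$, and an increasing bijection $I\mapsto I+q_I$ from $\cU$ onto $\cU'$. The $q_I$ are rational, with $q_I=0$ for the first interval and $q_I=1$ for the interval containing $1$.

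For each $\alpha$, let $I\in\cU$ contain $r_\alpha$, or be the first interval if $r_\alpha=0$. Subtract from $x_\alpha$ a member of $V_\alpha$ so that its value lies in $I$. Let $W_I$ be spanned by the modified basis vectors with value in $I$. By the definition of $r_\alpha$, every non-zero member of $W_I$ has value in $I$. Hence $V$ is the lexicographic direct sum of the $W_I$, and $W_I\cong G_{<\sup I}/G_{\le\inf I}$. We decompose $V$ along $\cU'$ in the same way. By $(*)$, corresponding summands are isomorphic by maps which shift values by $q_I$. The sum of these maps is the required automorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}(2)]
Say $b^n<a$ for all $n$. By overspill, $b^{2c^2}\le a$ for some non-standard $c$. Let $K_0\succ M$ be $\aleph_1$-saturated. In it choose $k_i$ for $i<\omega_1$ such that $1\le k_i<c/n$ for all $n\ge1$, and $2k_i\le k_j$ for $i<j$.

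We build an increasing elementary chain $\langle K_i:i<\omega_1\rangle$ of $\aleph_1$-saturated models, and nested intervals $J_i\subseteq[0,a)$, with $J_i$ coded in $K_{i+1}$ and $|J_i|=b^{2c(c-k_i-1)}$. By saturation, $K_i$ has an interval of size $b^{2c(c-k_i)}$ inside $[0,a)$ and inside all earlier $J_j$. Cut it into $b^{2c}$ equal pieces, and let $J_i$ be a piece whose index is wide over $K_i$. Then $J_i$ misses every set coded in $K_i$ of size at most $b^c$.

Let $K^*$ be an $\aleph_2$-saturated elementary extension of $\bigcup_iK_i$. Call a subset of $K^*$ \emph{thin} if, for some $i$, it is coded in $K_i$ and has size at most $b^{k_i}$. Let $K$ be the union of the thin sets. Products and definable images of thin sets are thin, so $\bigcup_iK_i\prec K\prec K^*$.

By the saturation of the $K_i$, any countably many thin sets are contained in a single thin set. Hence a countable type over $K$ is finitely satisfiable in one thin set, and so it is realized there. Thus $K$ is $\aleph_1$-saturated.

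The intervals $J_i$ have no common point in $K$. But the segment $[0,b)$ of $K$ is that of $K^*$, so in it every nested $\omega_1$-sequence of closed intervals has a common point. Therefore $[0,a)\not\cong[0,b)$ in $K$.
\end{proof}

We have not determined the least cardinality of a non-standard 3-o.r.\ model. By Theorems \ref{main} and \ref{second} it lies between $\covM$ and $(2^{\aleph_0})^+$.

\begin{question}
Does ZFC prove that there is a 3-o.r.\ model of cardinality $2^{\aleph_0}$?
\end{question}

\end{document}
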